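\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Zb}{\overline{\mathbb Z}_p}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\Zu}{\breve{\mathbb Z}_p}
\newcommand{\Qu}{\breve{\mathbb Q}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\Fr}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bi}{\mathbf i}
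\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}

\title{Fitting ideals of the duals of ray class groups\\ of CM-fields for wild moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K/k$ be a CM abelian extension. Kurihara conjectured, and Dasgupta and
Kakde proved, a formula away from $2$ for the Fitting ideal of the dual of the
minus ray class group of $K$ modulo a squarefree product of unramified primes.
Under the same condition on roots of unity, we prove a formula for an
{\it arbitrary} Galois stable modulus, which may contain any power of a wildly
ramified prime. The new local factors are built from resolvents and Gauss sums.
For sufficiently divisible moduli the result is an equivariant class number
formula at $s=1$. The main step is to prove an explicit form of the equivariant
local epsilon constant conjecture for {\it every} abelian extension of $p$-adic
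fields.
\end{abstract}

\section{Introduction}

Values of $L$-functions govern the Galois action on class groups as well as
their orders, and Fitting ideals are the usual way to make this precise. Let $k$
be a totally real field of degree $n$, and $K$ a CM-field which is finite and
abelian over $k$, with group $G$. For a nonzero $G$-stable ideal $\mm$ of
$\OO_K$ let $Cl_K^{\mm}$ be the ray class group modulo $\mm$.

Greither \cite{Gr} computed the Fitting ideal of the dual of the minus class
group from the equivariant Tamagawa number conjecture (eTNC), when the roots of
unity are cohomologically trivial. Kurihara \cite{Ku} took for $\mm$ the product
of the primes above a set $T$ of unramified primes, such that no nontrivial root
of unity is congruent to $1$ modulo $\mm$. He conjectured that, away from $2$,
\begin{equation}\label{Kur}
\Fitt\bigl((Cl_K^{\mm})^{-,\vee}\bigr)=\omega\prod_{v\in T}(1-N(v)\Fr_v^{-1})
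\prod_{v\ {\rm ramified}}\Bigl(N_{I_v},\,1-\frac{N_{I_v}}{\#I_v}\Fr_v^{-1}\Bigr),
\end{equation}
where $\omega$ is made from the primitive $L$-values at $0$, and he deduced this
from the eTNC. Dasgupta and Kakde \cite{DK} proved (\ref{Kur}), and the minus
part of the eTNC is now a theorem (\cite{BBDS}, \cite{DKS}). Atsuta and Kataoka
\cite{AK} treated the same ray class group without the dual, and Popescu and Yin
\cite{PY} passed from their result to $\mm=1$ under a hypothesis on ramification.

In this paper we drop the assumptions that $\mm$ is squarefree and unramified.
Theorem \ref{MT} determines the Fitting ideal of the $p$-part of
$(Cl_K^{\mm})^{-,\vee}$ for every odd $p$ and every $\mm$ modulo which no
primitive $p$-th root of unity is congruent to $1$. It contains (\ref{Kur}). The
answer is simplest when $\mm$ is sufficiently divisible. Put
$$\Theta_{\mm}(y_1,\dots,y_n)=\frac{1}{(\pi i)^n}
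\det\Bigl(\sum_{g\in G}\iota_a(gy_b)g^{-1}\Bigr)_{a,b}
\sum_{\chi\ {\rm odd}}L_{\mm}(1,\chi)\epsilon_\chi\qquad(y_b\in K),$$
where the $\iota_a:K\to\mathbb C$ extend the $n$ embeddings of $k$, and $L_\mm$
lacks the Euler factors at the primes dividing $\mm$. If
$\mathcal L=\bigoplus_b\ZZ[G]y_b$ is any free lattice in $K$ containing $\mm$,
Theorem \ref{MT2} says that, away from $2$,
$$\Fitt\bigl((Cl_K^{\mm})^{-,\vee}\bigr)
=\Fitt\bigl((\mathcal L/\mm)^{-,\vee}\bigr)\,\Theta_{\mm}(y_1,\dots,y_n),$$
and that $\Fitt((Cl_K^{\mm})^-)$ is generated by the values of $\Theta_\mm$ on
$n$-tuples of elements of $\mm$.

In \S\ref{sec2} we follow \cite{Gr} and \cite{Ku}, and use the theorem of
\cite{DKS}, to reduce the problem to the computation of one local determinant at
each prime. The global input gives no value for this determinant at a wildly
ramified prime above $p$. Theorem \ref{LT} computes it in terms of Gauss sums, for
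every abelian extension $L/F$ of $p$-adic fields. Such a formula is predicted by
the equivariant local epsilon constant conjecture of Breuning \cite{Br}, the
local version of a conjecture of Bley and Burns \cite{BB}. That conjecture was
known for tame extensions \cite{Br}, for $L$ abelian over $\QQ_p$ (\cite{Br},
\cite{BF}), and for certain weakly ramified extensions \cite{BC}. The related
conjecture of Kato is known for representations of $\Gal(\Qb/\QQ_p)$ of rank two
(\cite{Na}, \cite{RJ}). To our knowledge the case of an arbitrary $F$ was open.

We prove Theorem \ref{LT} in \S\ref{sec4}. We first show that the discrepancy in
the formula has bounded denominators in a Lubin--Tate tower. For $F=\QQ_p$ this
follows from Coleman's theory \cite{Co}. For general $F$ we use the product of
$[F:\QQ_p]$ Lubin--Tate periods, as in Fargues' Abel--Jacobi map \cite{Fa}
(compare Weinstein's explicit determinant \cite{We}). The new point is
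Proposition \ref{key}, which combines the partial Frobenius operators on this
product with a Vandermonde determinant. We then remove the denominators by
twisting with highly ramified characters, a device of Deligne \cite{De}. The
strategy of proving integrality through a large inverse limit is also that of
\cite{BBDS}.

\section{Ray class groups as Galois modules}\label{sec2}

We fix a prime $p$ and embeddings of $\overline{\QQ}$ in $\mathbb C$ and in
$\Qb$. We write $\epsilon_\chi$ for the idempotent of a character $\chi$, and
$\#$ for the involution of a group ring which inverts the group elements. As in
\cite{AK}, groups act on Pontryagin duals by $(gf)(x)=f(gx)$. This is why the
involution appearing in \cite{Ku} is absent from (\ref{Kur}). Reciprocity maps
$\rec$ send uniformizers to arithmetic Frobenius elements.

\subsection{Determinants and Fitting ideals}

Let $R$ be the group ring over $\ZZ_p$ of a finite abelian group, or a direct
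factor of it. We call a finitely generated $R$-module {\it perfect} if it is
cohomologically trivial, that is, of projective dimension at most $1$. If $M$ is
perfect and $M\otimes\QQ_p$ is free of rank $r$, there is an exact sequence
$0\to R^a\to R^{a+r}\to M\to0$. Let $\delta_M(v_1,\dots,v_r)\in R$ be the
determinant of the $a$ relations together with lifts of $v_1,\dots,v_r\in M$. It
generates $\Fitt(M/\langle v_1,\dots,v_r\rangle)$, so the alternating form
$\delta_M$ is well defined up to $R^\times$.

We use two of Kataoka's shifted Fitting ideals (\cite{Ka}; see \cite[\S2.2]{AK},
where they are written $\Fitt^{[1]}(Q^\vee)$ and $\Fitt^{\langle-1\rangle}(Q)$).

\begin{Lemma}[Kataoka]\label{shift}
Embed a finite $R$-module $Q$ in a finite perfect module $P$. The fractional
ideals
$$\Phi(Q)=\Fitt(P)^{-1}\Fitt((P/Q)^\vee),\qquad
\Phi'(Q)=\Fitt(P)^{-1}\Fitt(P/Q)$$
depend only on $Q$.
\end{Lemma}

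It follows that $\Phi$ is multiplicative in direct sums, and commutes with
induction and with passage to direct factors of $R$.

\subsection{Local modules}\label{local}

Let $F$ be a finite extension of $\QQ_l$ with residue field of order $q$. Let
$L/F$ be finite abelian, with group $D$, inertia group $I$ and a Frobenius
element $\Fr$. Put $N_I=\sum_{g\in I}g$ and $e_I=N_I/\#I$. We write $U_L$ for
the unit group, $U_L^{(m)}$ for the higher unit groups, and a hat for pro-$p$
completion.

Let $V_L$ be the pro-$p$ completion of the Gruenberg--Weiss module used in
\cite[\S2.1]{Ku}. Equivalently, it is the compact $\ZZ_p[D]$-module receiving the
universal continuous crossed homomorphism $\partial$ from $\Gal(\overline F/F)$.
We recall the following facts (\cite{GW}, \cite[\S V.6, \S VII.4]{NSW}). The
module $V_L$ is perfect, and there is an exact sequence
$$0\to\widehat U_L\to V_L\to W_L\to0,\quad
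W_L=\{(x,y)\in\ZZ_p[D]\oplus\ZZ_p[D/I]\mid\overline x=(1-\Fr^{-1})y\}.$$
If $g$ induces the $m$-th power of the Frobenius, $m\geq0$, then $\partial g$
maps to $(g-1,\Fr+\dots+\Fr^m)$. For $L'\supset L$ abelian over $F$, the module
$V_L$ is the module of $\Gal(L'/L)$-coinvariants of $V_{L'}$. The map
$V_{L'}\to V_L$ induces the norm on units and the natural projections on the
coordinates $x$ and $y$.

Define $\lambda:V_L\to W_L\to\QQ_p[D]$ by
$$\lambda=(1-e_I)x+e_Iy .$$
It identifies $W_L\otimes\QQ_p$ with $\QQ_p[D]$ and is compatible with change of
$L$. We have
\begin{equation}\label{xy}
x=(1-e_I\Fr^{-1})\lambda,\qquad N_Iy=N_I\lambda .
\end{equation}
Call an open $D$-stable subgroup $\UU$ of $U_L$ {\it admissible} if
$\widehat\UU$ is perfect. Then $M=V_L/\widehat\UU$ is perfect of rank one. We
define $c(\UU)\in\QQ_p[D]^\times/\ZZ_p[D]^\times$ by
$$\delta_M=c(\UU)\lambda .$$
If $L/F$ is unramified, $U_L$ is admissible and $c(U_L)=1$.

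\begin{Lemma}\label{L1}
{\rm(1)} For admissible $\UU$ we have
$c(\UU)\,\Phi(\widehat U_L/\widehat\UU)=(N_I,1-e_I\Fr^{-1})$.

\noindent{\rm(2)} If $l\neq p$ and $m\geq1$, then $U_L^{(m)}$ is admissible and
$c(U_L^{(m)})=1-qe_I\Fr^{-1}$.
\end{Lemma}

\begin{proof}
(1) Take $v\in M$ with $\lambda(v)\in\QQ_p[D]^\times$. Then $P=M/\langle v\rangle$
is finite and perfect, with Fitting ideal $(c(\UU)\lambda(v))$. It contains
$\widehat U_L/\widehat\UU$, with quotient $W_L/\langle v\rangle$. Since $W_L$ is
saturated in $\ZZ_p[D]\oplus\ZZ_p[D/I]$, the module $\Hom_D(W_L,\ZZ_p[D])$ is
generated by $x$ and $N_Iy$. By (\ref{xy}), $(W_L/\langle v\rangle)^\vee$ is
therefore the quotient of $\ZZ_p[D]$ by $(N_I,1-e_I\Fr^{-1})\lambda(v)$.

(2) Here $\widehat\UU=0$ and $M=V_L$. On the factors of $\ZZ_p[D]$ where the
prime-to-$p$ part of $I$ acts nontrivially, $\widehat U_L$ and $e_I$ vanish and
$\lambda$ is an isomorphism. So we may assume that $I$ is a $p$-group, and then
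$\#I$ divides $q-1$. The tame Galois group of $F$ is generated by a Frobenius
$g_0$ and a generator $g_1$ of inertia, with the relation $g_0g_1=g_1^qg_0$. Thus
$V_L$ is generated by $\partial g_0$ and $\partial g_1$, with the single relation
$$(g_0-1-(q-1)e_I)\,\partial g_1=(g_1-1)\,\partial g_0 .$$
Hence $\delta_M(\partial g_0)=g_0-1-(q-1)e_I$ and $\delta_M(\partial g_1)=g_1-1$.
Compare this with $\lambda(\partial g_0)=g_0-1+e_I$ and
$\lambda(\partial g_1)=g_1-1$.
\end{proof}

\subsection{Perfect ray class groups}

In this subsection $p$ is odd. We put $R=\ZZ_p[G]^-$ and
$M_p^-=(M\otimes\ZZ_p)^-$, and
$$\omega=\sum_{\chi\ {\rm odd}}L(0,\chi^{-1})\epsilon_\chi\in(\QQ[G]^-)^\times,$$
where the $L$-functions are primitive. Above each finite prime $v$ of $k$ we fix
a prime $w$ of $K$, and we apply \S\ref{local} to $K_w/k_v$. Choose admissible
subgroups $\UU_w$, equal to $U_{K_w}$ for almost all $v$. Let $\UU$ be the product
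of all their conjugates, and let $Cl_K^{\UU}$ be the quotient of the id\`ele class
group by $\UU$ and the archimedean components.

\begin{Proposition}\label{P1}
Suppose that $\UU$ contains no primitive $p$-th root of unity of $K$. Then
$(Cl_K^\UU)_p^-$ is perfect, and its Fitting ideal is generated by
$\omega\prod_vc(\UU_w)$.
\end{Proposition}

\begin{proof}
Let $S$ be the set of $v$ which ramify or have $\UU_w\neq U_{K_w}$. Let $T$
consist of two primes outside $S$, of distinct residue characteristics different
from $p$. Replacing $\UU_w$ by $U_{K_w}^{(1)}$ for $v\in T$ extends
$(Cl_K^\UU)_p^-$ by the perfect module $\bigoplus_{v\in T}R/(1-N(v)\Fr_v^{-1})$,
because of the hypothesis on roots of unity. By Lemma \ref{L1} (2) we may
therefore make this replacement. Put
$\omega^T=\omega\prod_{v\in T}(1-N(v)\Fr_v^{-1})$.

Take a large finite set $S'$ disjoint from $T$ and containing $S$ and the infinite
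primes. By \cite[\S2.2]{Ku} there is an exact sequence
$$0\longrightarrow\mathfrak A\stackrel{\Psi}{\longrightarrow}
\bigoplus_{v\in S'}W_v\longrightarrow(Cl_K^T)_p^-\longrightarrow0 .$$
Here $\mathfrak A$ is $R$-free of rank $\#S'$, we have
$W_v=R\otimes_{\ZZ_p[G_w]}W_{K_w}$ for finite $v$, and $W_v=R$ for infinite $v$.
Let $\lambda_v$ be induced by $\lambda$ for finite $v$, and be the identity for
infinite $v$. Then
\begin{equation}\label{etnc}
\det\bigl((\lambda_v)_v\circ\Psi\bigr)\in\omega^TR^\times .
\end{equation}
This is \cite[Theorem 3.6 (1)]{Ku}. That theorem is stated with the forms
$x+N_Iy=(1-e_I\Fr^{-1}+N_I)\lambda$ in place of $\lambda$, which accounts for its
factors $h_v$. It uses the minus part of \cite[Conjecture 3.4]{Ku}, which is
proved in \cite[Theorem 1]{DKS}.

The sequence comes from the snake lemma, after dividing the local modules by the
local units. Dividing by $\UU$ instead, we obtain $(Cl_K^\UU)_p^-$ as the
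cokernel of a lift $\mathfrak A\to\bigoplus_{v\in S'}M_v$ of $\Psi$. Here
$M_v=R\otimes(V_{K_w}/\widehat\UU_w)$ for finite $v$, and $M_v=R$ for infinite
$v$. Each $M_v$ has a presentation with one more generator than relations. So
the cokernel has a square presentation, and by Laplace expansion its determinant
is that of the composite of $\mathfrak A\to\bigoplus M_v$ with $(\delta_{M_v})_v$,
up to sign. By (\ref{etnc}) this is the nonzero divisor
$\omega^T\prod_{v\in S}c(\UU_w)$, up to a unit.
\end{proof}

\section{Fitting ideals}\label{sec3}

\subsection{Gauss sums and the Stickelberger ideal of a modulus}

Let $L/F$ be as in \S\ref{local}. We regard the characters of $D$ as characters
of $F^\times$. Let $\psi$ be a nontrivial additive character of $F$, and
$\mathfrak d^{-1}$ the largest fractional ideal on which it is trivial. If $\chi$
has conductor exponent $m$, and $c$ generates $\mathfrak d$ times the conductor,
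put
$$\tau(\chi)=\sum_{a\in U_F/U_F^{(m)}}\chi(a/c)\psi(a/c),\qquad
\tau_{L/F}=\sum_\chi\tau(\chi)\epsilon_\chi .$$
A change of $\psi$ multiplies $\tau_{L/F}$ by an element of $D$.

Now let $l=p$ and $d=[F:\QQ_p]$. Let $\sigma_1,\dots,\sigma_d\in\Gal(\Qb/\QQ_p)$
extend the embeddings of $F$. Let $\alpha_1=1,\alpha_2,\dots,\alpha_d$ be a
$\ZZ_p$-basis of $\OO_F$, and put $\sqrt{d_F}=\det(\sigma_i\alpha_j)$. For
$y,y_j\in L$ define elements of $\Qb[D]$ by
$$\rho_i(y)=\sum_{g\in D}\sigma_i(gy)g^{-1},\qquad
\Res(y_1,\dots,y_d)=\det(\rho_i(y_j)),$$
$$\varepsilon_{L/F}=\sqrt{d_F}\;\tau_{L/F}\,(1-q^{-1}e_I\Fr)^{-1}.$$
Suppose that $u=(u_1,\dots,u_d)$ generates a $\ZZ_p[D]$-submodule
$\langle u\rangle$ of finite index in $U_L^{(1)}$. This submodule is free, and
hence admissible. The following theorem is proved in \S\ref{sec4}.

\begin{Theorem}\label{LT}
For every prime $p$, every finite abelian extension $L/F$ of finite extensions of
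$\QQ_p$, and every such $u$, we have
$$c(\langle u\rangle)\in\varepsilon_{L/F}^{-1}\,\Res(\log u)\,\Zb[D]^\times .$$
\end{Theorem}

We return to $K/k$ and an odd prime $p$, and put $\overline R=\Zb[G]^-$. This ring
is faithfully flat over $R$, so an ideal of $R$ is determined by its extension to
$\overline R$. For a nonzero $G$-stable ideal $\mm$ of $\OO_K$, define fractional
ideals of $\overline R$ by
$$U_v(\mm)=\begin{cases}
(N_{I_v},\,1-e_{I_v}\Fr_v^{-1})&\mbox{if }w\nmid\mm,\\[1mm]
(1-N(v)e_{I_v}\Fr_v^{-1})&\mbox{if }w\mid\mm,\ w\nmid p,\\[1mm]
\varepsilon_{K_w/k_v}^{-1}\Res(\log u)\,
\Phi\bigl((1+\mm_w)/\langle u\rangle\bigr)&\mbox{if }w\mid\mm,\ w\mid p.
\end{cases}$$
In the last line $\mm_w=\mm\OO_{K_w}$, and $u$ is any tuple as above with entries
in $1+\mm_w$. If $\ord_w\mm>\ord_w(p)/(p-1)$, this factor depends only on the
additive module $\mm_w$. Indeed the logarithm identifies $1+\mm_w$ with $\mm_w$.
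So for a free lattice $\langle y\rangle\supset\mm_w$ in $K_w$ we may compute
$\Phi$ with $P=\langle y\rangle/\langle\log u\rangle$, and we get
$$U_v(\mm)=\varepsilon_{K_w/k_v}^{-1}\,\Res(y)\,
\Fitt\bigl((\langle y\rangle/\mm_w)^\vee\bigr).$$

\begin{Theorem}\label{MT}
Let $p$ be odd, and let $\mm$ be any nonzero $G$-stable ideal of $\OO_K$ modulo
which no primitive $p$-th root of unity of $K$ is congruent to $1$. Then
$$\Fitt_R\bigl(((Cl_K^{\mm})_p^-)^\vee\bigr)\,\overline R
=\omega\prod_vU_v(\mm).$$
\end{Theorem}

\begin{proof}
For $w\mid\mm$ take $\UU_w=1+\mm_w$ if $w\nmid p$, and $\UU_w=\langle u\rangle$ if
$w\mid p$. For $w\nmid\mm$ take any admissible $\UU_w$, and take $U_{K_w}$ if $v$
is unramified. Let $Q_w$ be the $p$-part of $(1+\mm_w)/\UU_w$ if $w\mid\mm$, and
of $U_{K_w}/\UU_w$ otherwise. The minus part of $\OO_K^\times\otimes\ZZ_p$
consists of roots of unity, so the hypothesis gives an exact sequence
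\begin{equation}\label{seq}
0\longrightarrow\bigoplus_vR\otimes_{\ZZ_p[G_w]}Q_w\longrightarrow(Cl_K^\UU)_p^-
\longrightarrow(Cl_K^\mm)_p^-\longrightarrow0 .
\end{equation}
By Lemma \ref{shift} and Proposition \ref{P1}, the Fitting ideal in question is
$\omega\prod_vc(\UU_w)\Phi(Q_w)$. In the three cases of the definition, the factor
at $v$ generates $U_v(\mm)$ by Lemma \ref{L1} (1), Lemma \ref{L1} (2) and Theorem
\ref{LT} respectively.
\end{proof}

If $w\mid p$ and $\ord_w\mm=1$, then $1+\mm_w=\widehat U_{K_w}$, and
$U_v(\mm)=(N_{I_v},1-e_{I_v}\Fr_v^{-1})$ by Lemma \ref{L1} (1) and Theorem
\ref{LT}. So for squarefree unramified $\mm$ we recover (\ref{Kur}).

\subsection{A formula at $s=1$}

We need the elementary counterpart of Theorem \ref{LT} for $l\neq p$.

\begin{Lemma}\label{L2}
If $l\neq p$, then $\tau_{L/F}(1-q^{-1}e_I\Fr)^{-1}(1-qe_I\Fr^{-1})$ is a unit of
$\Zb[D]$.
\end{Lemma}

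\begin{proof}
We may take $\mathfrak d=\OO_F$. All $\tau(\chi)$ are $p$-adic units. Consider a
local factor of $\Zb[D]$. If the prime-to-$p$ part of $I$ acts nontrivially on it,
all its characters are ramified with the same conductor. Our element is then the
image of $\sum_a\psi(a/c)\rec(a/c)$, which is integral with unit values.
Otherwise we may assume that $I$ is a $p$-group. For a uniformizer $\varpi$, the
element $g=\sum_{a\in U_F/U_F^{(1)}}\psi(a/\varpi)\rec(a/\varpi)$ has the value
$\tau(\chi)$ at ramified $\chi$ and $-\chi(\Fr)^{-1}$ at unramified $\chi$. So $g$
is a unit, and our element is $g\,(1+(q-1)e_I)$. This is a unit because $\#I$
divides $q-1$.
\end{proof}

Let $\Theta_\mm$ be as in the Introduction, and write $M'=(M\otimes\ZZ[1/2])^-$.

\begin{Theorem}\label{MT2}
Let $\mm\neq\OO_K$ be a nonzero $G$-stable ideal divisible by all the primes
ramified in $K/k$. Suppose that $\ord_w\mm>\ord_w(p)/(p-1)$ whenever $w$ divides
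both $\mm$ and an odd prime $p$. Then $\Theta_\mm$ takes values in $\QQ[G]^-$. For
any free lattice $\mathcal L=\bigoplus_{b=1}^n\ZZ[G]y_b$ in $K$ containing $\mm$
we have, over $\ZZ[1/2][G]^-$,
\begin{align*}
\Fitt\bigl(((Cl_K^\mm)')^\vee\bigr)
&=\Fitt\bigl(((\mathcal L/\mm)')^\vee\bigr)\,\Theta_\mm(y_1,\dots,y_n),\\
\Fitt\bigl((Cl_K^\mm)'\bigr)
&=\bigl(\Theta_\mm(x_1,\dots,x_n)\mid x_1,\dots,x_n\in\mm\bigr).
\end{align*}
\end{Theorem}

\begin{proof}
Write $\Res_K(x)$ for the determinant in the definition of $\Theta_\mm$. Put
$\tau=\prod_v\tau_{K_w/k_v}$, formed with the standard additive characters. For
odd $\chi$ the functional equation reads
$L(0,\chi^{-1})=\pm(\pi i)^{-n}\sqrt{d_k}\,\chi(\tau)L(1,\chi)$, with a sign
independent of $\chi$. Hence
\begin{equation}\label{FE}
\Theta_\mm(x)=\pm\,\omega\,\frac{\Res_K(x)}{\sqrt{d_k}\,\tau}
\prod_{v:\,w\mid\mm}\bigl(1-N(v)^{-1}e_{I_v}\Fr_v\bigr).
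\end{equation}
An element of $\Gal(\overline\QQ/\QQ)$, acting on coefficients, multiplies both
$\Res_K(x)$ and $\sqrt{d_k}\,\tau$ by its transfer to $G$ and by its sign on the
embeddings of $k$ (\cite[Chapter III, \S3]{Fr}). So $\Theta_\mm(x)$ is rational.

Fix an odd $p$, and extend $\Theta_\mm$ multilinearly to $K\otimes\QQ_p$. Take
$\UU$ as in the proof of Theorem \ref{MT}. Let $\mathcal L_0\subset\mm\otimes\ZZ_p$
be the free $\ZZ_p[G]$-lattice whose component at $w\mid p$ is $\log\UU_w$ if
$w\mid\mm$, and $\OO_{K_w}$ otherwise. For a basis $x^0$ of $\mathcal L_0$ made of
local bases, $\Res_K(x^0)$ is the product of the local resolvent determinants, up
to $\pm G$. If $w\nmid\mm$, then $v$ is unramified and the local determinant is
$\sqrt{d_{k_v}}$ times a unit (see the proof of Lemma \ref{tame}). By (\ref{FE}),
Theorem \ref{LT} and Lemmas \ref{L1} (2) and \ref{L2}, the elements
$\Theta_\mm(x^0)$ and $\omega\prod_vc(\UU_w)$ differ by a unit of $\overline R$,
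and hence by a unit of $R$. So $\Theta_\mm(x^0)$ generates
$\Fitt((Cl_K^\UU)_p^-)$.

The logarithm identifies the first term of (\ref{seq}) with
$((\mm\otimes\ZZ_p)/\mathcal L_0)^-$. This module also embeds in the perfect
module $((\mathcal L\otimes\ZZ_p)/\mathcal L_0)^-$, which has Fitting ideal
$(\Theta_\mm(x^0)/\Theta_\mm(y))$, and the quotient is $(\mathcal L/\mm)_p^-$.
Computing $\Phi$ from both embeddings gives the first formula. Computing $\Phi'$
gives $\Fitt((Cl_K^\mm)_p^-)=\Fitt((\mathcal L/\mm)_p^-)\Theta_\mm(y)$. This is
the second formula, since $\Fitt(\mathcal L/\mm)$ is generated by the determinants,
with respect to $y$, of the $n$-tuples in $\mm$.
\end{proof}

\section{Lubin--Tate extensions}\label{sec4}

In this section we prove Theorem \ref{LT}. The prime $p$ is arbitrary, and the
letter $n$ is free again. Let $d=ef$ and $q=p^f$, and let $\varpi$ be a
uniformizer of $F$. Let $C$ be the completion of $\Qb$, with $\ord_p(p)=1$. Let
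$\Zu\subset C$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, with
fraction field $\Qu$ and Frobenius $\varphi$. A change of the $\sigma_i$ multiplies
$\Res$ by an element of $\pm D$. So we may assume that $\sigma_i$ acts on $\Zu$ as
$\varphi^{-r_i}$, with $0\leq r_i<f$.

\subsection{An element $z$}

Since $V_L\otimes\QQ_p$ is free of rank $d+1$, there is a unique
$z_L\in\Qb[D]^\times$ such that
\begin{equation}\label{zL}
\varepsilon_{L/F}\,\delta_{V_L}(v,u_1,\dots,u_d)
=z_L\,\lambda(v)\Res(\log u_1,\dots,\log u_d)
\end{equation}
for all $v\in V_L$ and $u_j\in U_L^{(1)}$. Theorem \ref{LT} says that $z_L$ is a
unit of $\Zb[D]$.

\begin{Lemma}\label{tame}
{\rm(1)} If $L/F$ is unramified, $z_L$ is a unit of $\Zb[D]$.

\noindent{\rm(2)} If $p\nmid\#D$, then $\prod_\chi\chi(z_L)$ is a unit of $\Zb$.
\end{Lemma}

\begin{proof}
In both cases $\lambda:W_L\to\ZZ_p[D]$ is bijective, and we take $v$ with
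$\lambda(v)=1$. Let $\mathfrak P$ be the maximal ideal of $\OO_L$. For large $m$
the module $U_L^{(m)}\simeq\mathfrak P^m$ is free, because $L/F$ is tame. If $u$
is a basis, $\delta_{V_L}(v,u)$ generates $\Fitt(U_L^{(1)}/U_L^{(m)})$.

(1) The graded pieces of the unit filtration are isomorphic to
$\mathbb F_p[D]^f$, so this ideal is $(q^{m-1})$. Take
$\log u_j=\varpi^m\alpha_j\beta$, where $\beta$ generates $\OO_L$ over $\OO_F[D]$.
The $\rho_i(\beta)$ are units, as $L/F$ has unit discriminant. So $\Res(\log u)$
is $q^m\sqrt{d_F}$ times a unit, while $\varepsilon_{L/F}$ is $q\sqrt{d_F}$ times
a unit.

(2) Let $q_L=\#\OO_L/\mathfrak P$, and take the product of (\ref{zL}) over all
$\chi$. Up to units, $\delta_{V_L}(v,u)$ gives $q_L^{m-1}$ and $\Res(\log u)$ gives
$q_L^m\sqrt{d_L}$. Since $\tau(\chi)\tau(\chi^{-1})$ is the norm of the conductor
up to sign, the conductor-discriminant formula shows that $\varepsilon_{L/F}$
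gives $q_L\sqrt{d_L}$.
\end{proof}

Let $F_n$ be the Lubin--Tate extension of level $n$ attached to $\varpi$, and
$F_\infty=\bigcup F_n$. Let $E_N/F$ be unramified of degree $N$. For a multiple
$N_0$ of $p-1$ put
$$L_\infty=\bigcup_nF_nE_{N_0p^n},\quad\mathcal G=\Gal(L_\infty/F),\quad
\Lambda=\ZZ_p[[\mathcal G]],\quad\breve\Lambda=\Zu[[\mathcal G]].$$
The field $L_\infty$ contains $\mu_{p^\infty}$, and for suitable $N_0$ it contains
any given finite abelian extension of $F$. The group $\mathcal G$ is the product
of $\ZZ_p^{d+1}$ and a finite group. From now on $L$ runs over the finite
subextensions of $L_\infty/F$.

The $\Lambda$-module $V=\varprojlim V_L$ is finitely generated. Choose a surjection
$\Lambda^{a+d+1}\to V$. The kernels of the maps $\ZZ_p[D]^{a+d+1}\to V_L$ are free
of rank $a$ and surject onto one another. By Nakayama's lemma they have compatible
bases. We obtain a presentation
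\begin{equation}\label{pres}
\Lambda^a\longrightarrow\Lambda^{a+d+1}\longrightarrow V\longrightarrow0,
\end{equation}
and we use it to normalize all the $\delta_{V_L}$. The other terms of (\ref{zL})
are compatible with change of $L$, so we get an element
$$z=(z_L)_L\in\varprojlim C[D].$$
We shall show first that $z\in\breve\Lambda[1/p]$, and then that $z$ is integral.

\subsection{Power series $\kappa_b$}

Let $\mm^\flat$ be the maximal ideal of the tilt of $\OO_C$. Let
$B^+\supset A_{\rm inf}$ be the period ring of \cite{FF}, with the map
$\theta:B^+\to C$, $[y]\mapsto y^\sharp$. Let $F_0$ be the maximal unramified
subfield of $F$. The Lubin--Tate group with logarithm
$\sum_{t\geq0}\varpi^{-t}X^{q^t}$ makes $\mm^\flat$ an $F$-vector space, and we
write $a*y$ for the action. For $a\in\OO_F$ it is given by a power series over
$\mathbb F_q$, and $\varpi*y=y^q$. Put
$$\mathrm{Log}(X)=\sum_{t\in\ZZ}\varpi^{-t}X^{q^t}.$$
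We use two facts from Lubin--Tate theory (\cite[Chapter 4]{FF}).

\begin{itemize}
\item[(a)] The map $y\mapsto\mathrm{Log}([y])$ from $\mm^\flat$ to the domain
$B^+\otimes_{F_0}F$ is injective and $F$-linear.
\item[(b)] A generator of the Tate module defines a nonzero $\bx\in\mm^\flat$. All
the $(\bx^{p^t})^\sharp$ lie in the completion of $F_\infty$, and
$$\sum_{t\in\ZZ}\varpi^{-t}(\bx^{q^t})^\sharp=0,\qquad
(\rec(a)^{-1}\bx)^{q^{\ord_Fa}}=a*\bx\quad(a\in F^\times).$$
\end{itemize}

Let $\mathcal B$ be the ring of series $H=\sum_mc_mX^m$ in $X_1,\dots,X_d$, with
$m\in\ZZ[1/p]_{\geq0}^d$ and $c_m\in\Qu$, such that $\ord_pc_m+\varrho|m|$ tends to
infinity for every $\varrho>0$. Here $|m|=\sum m_j$, and limits are along the
complements of finite sets. It is a domain, complete for the family of valuations
$v_\varrho(H)=\min_m(\ord_pc_m+\varrho|m|)$. Extend $\varphi$ to $\mathcal B$ by
$X_j\mapsto X_j^p$, and extend $\varphi^f$ to $\mathcal B\otimes_{F_0}F$
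$F$-linearly. As $q\varpi^{-d}$ is a unit, there is a nonzero
$\Omega\in\Qu\otimes_{F_0}F$ with $\varphi^f\Omega=q\varpi^{-d}\Omega$. Put
$$\Xi=\Omega\prod_{j=1}^d\mathrm{Log}(X_j),\qquad
\Xi_b=\sum_{r=0}^{f-1}p^{-r}\varphi^r\Tr_{F/F_0}(b\,\Xi)\in\mathcal B
\quad(b\in F).$$
Then $\varphi^f\Xi=q\Xi$ and $\varphi\Xi_b=p\Xi_b$.

\begin{Lemma}\label{kappa}
There is a unique $\kappa_b\in\mathcal B$ with coefficients in $\Zu$ and constant
term $1$ such that $\log\kappa_b=\Xi_b$. It has the following properties.

\noindent{\rm(1)} It is symmetric, $\kappa_{b+b'}=\kappa_b\kappa_{b'}$, and every
monomial of $\kappa_b-1$ involves all the variables. Replacing any one $X_j$ by
$X_j^q$ turns $\kappa_b$ into $\kappa_{\varpi b}$.

\noindent{\rm(2)} For fixed $\varrho$, we have
$v_\varrho(\kappa_{\varpi^s}-1)\geq s/e-O(1)$ as $s\to\infty$.

\noindent{\rm(3)} For $y_j\in\mm^\flat$ and $a_j\in F^\times$ we have, in
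$A_{\rm inf}$,
$$\kappa_b([a_1*y_1],\dots,[a_d*y_d])=\kappa_{ba_1\cdots a_d}([y_1],\dots,[y_d]).$$
\end{Lemma}

\begin{proof}
An integral series $H$ with constant term $1$ has $v_\varrho(H-1)>0$, so $\log H$
is defined. If $\log H=0$, then $H^{p^s}=1$ for some $s$. Since
$1+H+\dots+H^{p^s-1}$ has nonzero constant term, $H=1$. This proves uniqueness.

We have $\Xi_b=\sum_{t\in\ZZ}p^{-t}\varphi^t\Xi_b^0$, where
$$\Xi_b^0=\sum_{0\leq t_1+\dots+t_d<d}
\Tr_{F/F_0}(b\,\Omega\varpi^{-t_1-\dots-t_d})\,X_1^{q^{t_1}}\cdots X_d^{q^{t_d}}.$$
The coefficients of $\Xi_b^0$ are bounded, and the degrees of its monomials are at
least $1$ and tend to infinity. Expanding the coefficients in Teichm\"uller
representatives, write $\Xi_b^0=\sum_\nu p^{s_\nu}Y_\nu$, where each $Y_\nu$ is a
monomial with Teichm\"uller coefficient. The degree of $Y_\nu^{p^{s_\nu}}$ tends to
infinity. Let $\mathrm{AH}$ be the Artin--Hasse exponential. The series
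$$E(Y)=\mathrm{AH}(Y)\prod_{t\geq1}\exp(p^tY^{1/p^t})$$
is integral, and its logarithm is $\sum_{t\in\ZZ}p^{-t}Y^{p^t}$. So
$\kappa_b=\prod_\nu E(Y_\nu^{p^{s_\nu}})$ converges and has logarithm $\Xi_b$.

Assertion (1) follows from this formula and from uniqueness. Uniqueness also gives
$\kappa_b=\prod_j\kappa_{\alpha_j}^{b_j}$ for $b=\sum b_j\alpha_j$ with
$b_j\in\ZZ_p$. For $b=\varpi^s$ the $b_j$ are divisible by $p^{\lfloor s/e\rfloor}$,
and (2) follows. The two sides of (3) have the same logarithm in $B^+$ by (a), and
both map to $1$ under $A_{\rm inf}\to\Zu$. The argument for uniqueness shows that
they are equal.
\end{proof}

Fix $N=N_0p^n$. Put $\mathcal K=F_\infty E_N$, and let $\mathcal E$ be the set of
$\QQ_p$-embeddings of $\mathcal K$ in $C$. The algebra
$\mathcal A_0=C\otimes\mathcal K^{\otimes d}$, with tensor products over $\QQ_p$,
is the algebra of locally constant functions $\mathcal E^d\to C$. Let $\mathcal A$
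be its completion for the tensor product norm. We write $y_{(j)}$ for an element
placed in the $j$-th copy of $\mathcal K$. Elements of $\mathcal A$ can be
evaluated on $\mathcal E^d$, but need not be determined by their values. This is
the reason for Lemma \ref{alg} below.

For $i\in\ZZ$ put
\begin{equation}\label{idem}
\one_i=\frac1{q^N-1}\sum_{\zeta\in\mu_{q^N-1}}\zeta^{-1}\otimes\zeta^{p^i}
\ \in\ \Zu\otimes\OO_{\mathcal K}.
\end{equation}
This is the characteristic function of the set of $s\in\mathcal E$ acting as
$\varphi^{-i}$ on $\mu_{q^N-1}$, and it depends only on $i$ modulo $fN$. For
$\bi=(i_1,\dots,i_d)\in\ZZ^d$ and $H=\sum c_mX^m$ put
$$H\langle\bi\rangle=\sum_mc_m\prod_{j=1}^d
\bigl(\one_{i_j}(\bx^{p^{i_j}m_j})^\sharp\bigr)_{(j)} .$$
This defines a continuous homomorphism from $\mathcal B$ to the direct factor of
$\mathcal A$ with identity $\one_{\bi}=\prod_j(\one_{i_j})_{(j)}$. It extends to
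series with coefficients in $C$. Finally, put
$$\mathcal V=\sum_{w\in S_d}\sgn(w)\,\alpha_w,\qquad
\alpha_w=\alpha_{w(1)}\otimes\dots\otimes\alpha_{w(d)}.$$
The value of $\mathcal V$ at $s\in\mathcal E^d$ is $\sgn(w)\sqrt{d_F}$ if
$s_j|_F=\sigma_{w(j)}|_F$ for all $j$ and some permutation $w$. It is $0$
otherwise.

\begin{Lemma}\label{alg}
Let $\one\in\mathcal A_0$ be the characteristic function of the support of
$\mathcal V\one_\bi$. Then $\one\,\Xi_b\langle\bi\rangle=0$, and
$\one\,\kappa_b\langle\bi\rangle$ lies in $\mathcal A_0$.
\end{Lemma}

\begin{proof}
Writing the trace as a sum over embeddings, we see that $\Xi_b$ is a $C$-linear
combination of the products
$$\prod_{j=1}^d\ \sum_{t\in\ZZ}\sigma(\varpi)^{-t}X_j^{p^rq^t},$$
where $\sigma$ is an embedding of $F$ and $\sigma|_{F_0}=\varphi^r$. Fix $\sigma$.
Then $\one=\sum_j\one^{(j)}$, where $\one^{(j)}$ is cut out by the condition
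$s_j|_F=\sigma$. If $\one^{(j)}\neq0$, then $i_j+r=ft_0$ for an integer $t_0$, and
$\one^{(j)}\sigma(\varpi)=\one^{(j)}\varpi_{(j)}$. After multiplication by
$\one^{(j)}$, the $j$-th factor of the product therefore becomes
$\one^{(j)}\bigl(\sum_t\varpi^{-t}(\bx^{q^{t+t_0}})^\sharp\bigr)_{(j)}$. This is
zero by (b), which proves the first assertion.

By density, there is a small $\beta\in\one_\bi\mathcal A$ such that
$\kappa'=\kappa_b\langle\bi\rangle\exp\beta$ lies in $\mathcal A_0$. Finite
dimensional subalgebras are closed, so $\log\kappa'\in\mathcal A_0$. By the first
assertion $\one\beta=\one\log\kappa'$ lies in $\mathcal A_0$. Hence so does
$\one\kappa_b\langle\bi\rangle=\one\kappa'\exp(-\one\beta)$.
\end{proof}

Put $\bx_i=\sigma_i(\bx)^{p^{r_i}}$ and
$k_b=\kappa_b([\bx_1],\dots,[\bx_d])\in A_{\rm inf}$. Define
$$\psi(b)=\theta(k_b)\qquad(b\in F).$$
This is the value of $\kappa_b\langle r_1,\dots,r_d\rangle$ at
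$(\sigma_1,\dots,\sigma_d)$. So $\log\psi(b)=0$ by Lemma \ref{alg}, and $\psi$ is a
continuous character $F\to\mu_{p^\infty}$.

The character $\psi$ is nontrivial. Otherwise $k_b=(k_{b/p^s})^{p^s}$ would lie in
$1+(p,\ker\theta)^{s+1}$ for all $s$, so that $k_b=1$ for all $b$. Then all $\Xi_b$
would vanish at $([\bx_1],\dots,[\bx_d])$. By the independence of the
automorphisms of $F_0$ and the nondegeneracy of the trace, so would $\Xi$. This
contradicts (a).

Multiplying $\Omega$ by an element of $F^\times$, we may assume that $\psi$ has
$\mathfrak d=\OO_F$. From now on we form the Gauss sums with this $\psi$.

\subsection{Bounded denominators}

We call a $\QQ_p$-linear map $\ell:L_\infty\to\QQ_p$ {\it integral} if
$\ell(\log u)\in\ZZ_p$ for every principal unit $u$ of $L_\infty$. Such a map sends
integers to $p^{-2}\ZZ_p$. So it extends to the completion of $L_\infty$, where it
has the same property. Let $y\in\mm^\flat$ be such that all the $(y^{p^t})^\sharp$
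lie in this completion. Since
$$\sum_{t\geq-s}p^{-t}(y^{p^t})^\sharp=p^s\log\mathrm{AH}((y^{1/p^s})^\sharp),$$
letting $s\to\infty$ gives $\sum_{t\in\ZZ}p^{-t}\ell((y^{p^t})^\sharp)=0$. Apply
this to the multiples of $y$ by $\mathbb F_{q^N}^\times$, and use (\ref{idem}). With
$\ell$ extended $C$-linearly, we obtain
\begin{equation}\label{star}
\sum_{t\in\ZZ}p^{-t}\,\ell\bigl(\one_t(y^{p^t})^\sharp\bigr)=0 .
\end{equation}

Let $\ell_1,\dots,\ell_d$ be integral. Write
$\ell_j(y)=\Tr_{L/\QQ_p}(\xi_{j,L}\,y)$ for $y\in L$, and put
$$\nu_L=\Res(\xi_{1,L},\dots,\xi_{d,L})=\sum_{g\in D}\nu_L[g]\,g .$$
The $\xi_{j,L}$ are compatible under traces, so the $\nu_L$ are compatible under
projections. Let $P\in\ZZ[Y]$ be divisible by $(Y-1)^{d+1}$. For $m\in\ZZ$ put
$$S_m=\sum_{a\in\varpi^mU_F/U_F^{(n')}}P(\psi(a))\,\nu_{F_{n'}E_N}[\rec(a)] .$$
This does not depend on the choice of $n'\geq\max(1,-m)$, and it vanishes for
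$m\geq0$.

\begin{Proposition}\label{key}
We have $\sqrt{d_F}\,S_m\in p^{-2d}\Zu$ for all $m$, and
$\sum_{m<0}q^{-m}S_m=0$.
\end{Proposition}

\begin{proof}
Let $\ell=1\otimes\ell_1\otimes\dots\otimes\ell_d:\mathcal A\to C$, and
$H=P(\kappa_1)=\sum c_{\mathbf m}X^{\mathbf m}$. For $w\in S_d$ and $\bi\in\ZZ^d$
put $|\bi|=\sum i_j$ and
$$T_w(\bi)=p^{-|\bi|}\,\ell\bigl(\alpha_wH\langle\bi\rangle\bigr)
\ \in\ p^{-|\bi|-2d}\Zu .$$
By Lemma \ref{kappa} (1), adding $fN$ to $i_j$ has an effect which does not depend
on $j$. So $T_w$ is a function on the group
$$\mathcal I=\ZZ^d/\{\bi\in fN\ZZ^d\mid|\bi|=0\},$$
which has rank one. Put $r=\sum r_i$. We claim that
\begin{align}
\sum_{\bi\in\mathcal I}T_w(\bi)&=0\qquad\mbox{for every }w,\label{c1}\\
\sum_{\bi\in\mathcal I,\ |\bi|=r+fm}\ \sum_w\sgn(w)T_w(\bi)
&=p^{-r}q^{-m}\sqrt{d_F}\,S_m,\label{c2}
\end{align}
and that $\sum_w\sgn(w)T_w(\bi)=0$ if $|\bi|\not\equiv r\pmod f$. These claims
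imply the proposition.

To prove (\ref{c1}), let $j$ be the index with $w(j)=1$, so that the $j$-th factor
of $\alpha_w$ is $1$. The group $\mathcal I$ is a finite disjoint union of lines in
the $j$-th direction. On such a line, the sum of $T_w$ is a power of $p$ times
\begin{equation}\label{double}
\sum_{t\in\ZZ}\sum_{\mathbf m}c_{\mathbf m}\,p^{-t}
\ell_j\bigl(\one_t(\bx^{p^tm_j})^\sharp\bigr)
\prod_{h\neq j}\ell_h\bigl(\alpha_{w(h)}\one_{i_h}(\bx^{p^{i_h}m_h})^\sharp\bigr).
\end{equation}
We check that the terms of this double series tend to $0$. This is clear for each
fixed $t$, and it holds uniformly in $\mathbf m$ as $t\to-\infty$. For $t\geq0$ put
$s=\lfloor t/f\rfloor$. Replacing $X_j$ by $X_j^{q^s}$ turns $H$ into
$P(\kappa_{\varpi^s})$. So for a small $\varrho>0$ independent of $t$, Lemma
\ref{kappa} (2) shows that all the terms with index $t$ have valuation at least
$$v_\varrho(P(\kappa_{\varpi^s}))-fs-O(1)\ \geq\ (d+1)s/e-fs-O(1)\ =\ s/e-O(1).$$
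We may therefore sum over $t$ first in (\ref{double}). Every monomial of $H$ has
$m_j>0$, so each inner sum vanishes by (\ref{star}). This proves (\ref{c1}).

Next, $\sum_w\sgn(w)T_w(\bi)=p^{-|\bi|}\ell(h)$ with
$h=\mathcal VH\langle\bi\rangle$. By Lemma \ref{alg}, $h$ lies in
$C\otimes L^{\otimes d}$ for $L=F_{n'}E_N$ and large $n'$. Hence
$$\ell(h)=\sum_sh(s)\prod_js_j(\xi_{j,L}),$$
where $s$ runs over the $d$-tuples of embeddings of $L$. Only those $s$ contribute
for which $\one_\bi(s)=1$ and $s_j|_F=\sigma_{w(j)}|_F$ for some permutation $w$.
For given $w$, the pairs $(s,\bi)\in\mathcal E^d\times\ZZ^d$ with these properties
correspond bijectively to the tuples $(a_j)\in(F^\times)^d$, by
$$s_j=\sigma_{w(j)}\rec(a_j)^{-1},\qquad i_j=r_{w(j)}+f\ord_Fa_j .$$
Put $a=a_1\cdots a_d$. Then $|\bi|=r+f\ord_Fa$, which gives the last of our claims.
The map $y\mapsto\sigma_i(y)^{p^{r_i}}$ fixes $\mathbb F_q$, so it commutes with
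the action of $F$. By (b) we get $s_j(\bx)^{p^{i_j}}=a_j*\bx_{w(j)}$. Lemma
\ref{kappa} (1) and (3) now give
$$h(s)=\sgn(w)\sqrt{d_F}\,P(\psi(a)).$$
Pass from $\ZZ^d$ to $\mathcal I$, and from $\mathcal E$ to the embeddings of $L$.
Then the tuples with a given class of $a$ modulo $U_F^{(n')}$ correspond
bijectively to the tuples $(g_j)\in D^d$ with product $\rec(a)$. Finally,
$$\sum_w\sgn(w)\sum_{g_1\cdots g_d=g}\ \prod_j\sigma_{w(j)}(g_j^{-1}\xi_{j,L})
=\nu_L[g].$$
This proves (\ref{c2}).
\end{proof}

For an integer $a>1$ prime to $p$, put $\beta_a=\rec(pa)^{-1}-a^d\in\Lambda$.

\begin{Corollary}\label{bounded}
The family
$\bigl(\beta_a(1-e_I\Fr^{-1})\,\varepsilon_{L/F}\,\nu_L^\#\bigr)_L$ lies in
$\breve\Lambda[1/p]$.
\end{Corollary}

\begin{proof}
Put $b=pa$, write $\prod_{i=0}^d(T-b^i)=\sum_hn_hT^h$, and take
$P(Y)=\sum_hn_hY^{b^h}$. Since $(Y\frac{d}{dY})^iP$ vanishes at $1$ for
$0\leq i\leq d$, this polynomial is divisible by $(Y-1)^{d+1}$. Let $dy$ be the
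Haar measure on $F$ giving $\OO_F$ volume $1$. In the group ring of
$L_n=F_nE_{N_0p^n}$ consider
$$\mathcal T_n=\int_{\ord_Fy\geq-n}P(\psi(y))\rec(y)^{-1}dy
=\sum_{m=-n}^{-1}q^{-m-n}\!\!\sum_{y\in\varpi^mU_F/U_F^{(n)}}\!\!
P(\psi(y))\rec(y)^{-1}.$$
By Proposition \ref{key}, the coefficient of $1$ in
$\sqrt{d_F}\,\nu_{L_n}\mathcal T_n$ is
$$\sqrt{d_F}\sum_{m\geq-n}q^{-m-n}S_m=-\sqrt{d_F}\sum_{m<-n}q^{-m-n}S_m
\ \in\ p^{-2d}\Zu .$$
Replacing $\ell_1$ by $\ell_1\circ g^{-1}$ multiplies $\nu_{L_n}$ by $g$. So all the
coefficients lie in $p^{-2d}\Zu$.

For a character $\chi$ of $D$ and large $n$, the integral
$\int_{\ord_Fy\geq-n}\psi(y)\chi(y)dy$, taken in $\mathbb C$, is $\tau(\chi)$ if
$\chi$ is ramified. It is $(1-\chi(\Fr)^{-1})/(1-q^{-1}\chi(\Fr))$ if $\chi$ is
unramified. Substitute $b^hy$ for $y$. For fixed $L$ and large $n$, we find that
$(\sqrt{d_F}\,\nu_{L_n}\mathcal T_n)^\#$ projects to
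$$\prod_{i=0}^d\bigl(p^d\rec(b)^{-1}-b^i\bigr)\cdot
(1-e_I\Fr^{-1})\,\varepsilon_{L/F}\,\nu_L^\# .$$
This element therefore lies in $p^{-2d}\Zu[D]$ for every $L$. The factors with
$i<d$ are units of $\Lambda[1/p]$, and the factor with $i=d$ is $p^d\beta_a$.
\end{proof}

\begin{Proposition}\label{measure}
We have $z\in\breve\Lambda[1/p]$.
\end{Proposition}

\begin{proof}
Let $J$ be the ideal of all $j\in\breve\Lambda[1/p]$ with
$jz\in\breve\Lambda[1/p]$. Let $\phi_0:V\to\Lambda$ be the coordinate $x$, whose
image is the augmentation ideal. Let $\phi_1,\dots,\phi_d:V\to\Lambda$ be any
$\Lambda$-linear maps. For $j\geq1$, the map which $\phi_j$ induces on $U_L^{(1)}$
has the form $u\mapsto\sum_g\ell_j(\log gu)g^{-1}$, for a linear form $\ell_j$ on
$L$. Compatibility with norms means that these forms extend one another, so they
define an integral form on $L_\infty$. From the identity
$$\sum_g\Tr_{L/\QQ_p}(\xi\cdot gy)g^{-1}=\sum_i\rho_i(\xi)^\#\rho_i(y)$$
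we get $\det(\phi_i(u_j))_{1\leq i,j\leq d}=\nu_L^\#\Res(\log u)$. Together with
(\ref{xy}) and (\ref{zL}), this gives an equality of alternating forms on $V_L$:
$$z_L\cdot\phi_0\wedge\dots\wedge\phi_d
=(1-e_I\Fr^{-1})\,\varepsilon_{L/F}\,\nu_L^\#\cdot\delta_{V_L}.$$
By Corollary \ref{bounded}, $J$ contains
$\beta_a\det(\phi_i(v_j))_{0\leq i,j\leq d}$ for all $v_0,\dots,v_d\in V$.

Let $\mathfrak P$ be a prime of $\breve\Lambda[1/p]$ which either has height at most
one, or is the kernel of a nontrivial character of finite order. We show that
$J\not\subset\mathfrak P$. Put $\mathfrak p=\mathfrak P\cap\Lambda$. In the first
case $\Lambda_{\mathfrak p}$ is a field or a discrete valuation ring, and
$V_{\mathfrak p}$ has rank at least $d+1$ by (\ref{pres}). In the second case the
first map of (\ref{pres}) has rank $a$ at the character, so $V_{\mathfrak p}$ is
free of rank $d+1$. In both cases $\phi_0$ is surjective at $\mathfrak p$, because
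the augmentation ideal has height $d+1\geq2$ and corresponds to the trivial
character. So we can choose the $\phi_i$ and $v_j$ with
$\det(\phi_i(v_j))\notin\mathfrak p$.

No $\beta_a$ vanishes at a character of finite order. The elements $\beta_{1+p}$
and $\beta_{(1+p)^2}$ generate the ideal
$$\bigl(\rec(p)-1,\ \rec(1+p)-(1+p)^{-d}\bigr).$$
It lies in no prime of height at most one, since $\rec(p)$ and $\rec(1+p)$ generate
a closed subgroup of $\mathcal G$ of $\ZZ_p$-rank two. Hence
$J\not\subset\mathfrak P$.

The ring $\breve\Lambda[1/p]$ is a finite product of noetherian normal domains, and
$J$ lies in no prime of height at most one. So the homomorphism
$J\to\breve\Lambda[1/p]$, $j\mapsto jz$, is multiplication by some
$z'\in\breve\Lambda[1/p]$. Moreover $\chi(z)=\chi(z')$ for every nontrivial $\chi$
of finite order, as $\chi(J)\neq0$. Thus $z_L-z_L'=\gamma N_D/\#D$ for a constant
$\gamma$ independent of $L$. For unramified $L$ the left side has bounded
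denominators, by Lemma \ref{tame} (1). Therefore $\gamma=0$.
\end{proof}

\subsection{Cyclotomic twists}

It remains to show that $z$ has no denominator at all.

\begin{Proposition}\label{integral}
For every $L$ we have $z_L\in\Zu[D]$.
\end{Proposition}

\begin{proof}
Put $M_n=L(\mu_{p^n})$, and fix a rational number $\epsilon>0$. By
\cite[\S3.2]{Ta1}, the valuation of the different of $M_m/\QQ_p(\mu_{p^m})$ tends
to $0$. Choose $m\geq2$ so that this different times the maximal ideal of
$\OO_{M_m}$ has valuation less than $\epsilon$, and so that
$M_m\cap\QQ_p(\mu_{p^\infty})=\QQ_p(\mu_{p^m})$.

Let $\Gamma$ be the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ_p$.
Let $\eta$ be a character of $\Gamma$ of conductor $p^n$, with $n$ even and large.
Let
$$t_\eta:C[\Gal(M_n/F)]\longrightarrow C[D],\qquad g\longmapsto\eta(g)\,g|_L .$$
We estimate $t_\eta(z_{M_n})$ from (\ref{zL}), treating its terms in turn.

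{\it Resolvents.} Identify $H=\Gal(M_n/M_m)$ with $(1+p^m\ZZ_p)/(1+p^n\ZZ_p)$.
There is a primitive $p^n$-th root of unity $\zeta_0$ with $\eta(1+t)=\zeta_0^t$
for $t\in p^{n/2}\ZZ_p$. Summing first over $1+p^{n/2}\ZZ_p$, we see that for
$a\in\ZZ_p^\times$ the sum $\sum_{h\in H}\eta(h)^{-1}\zeta_0^{ah}$ is $p^{n/2}$
times a root of unity if $a\equiv1\pmod{p^m}$, and is $0$ otherwise.

Let $y$ be in the maximal ideal of $\OO_{M_m}$, let $\zeta$ be a primitive $p^n$-th
root of unity, and put $u=\mathrm{AH}(y\zeta)$. Then $\log u-y\zeta$ lies in
$M_{n-1}$, and $t_\eta\rho_i$ vanishes on $M_{n-1}$. By the previous paragraph,
$$\bigl(t_\eta\rho_i(\log u)\bigr)_i=p^{n/2}\sum_ss(y)\,b_s\ \in\ C[D]^d .$$
Here $s$ runs over the embeddings of $M_m$ which send $\zeta^{p^{n-m}}$ to
$\zeta_0^{p^{n-m}}$. For $s=\sigma_ig$, the vector $b_s$ is the $i$-th basis vector
times $g^{-1}$ and a root of unity, and it does not depend on $y$. These $s$ are the
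extensions of a single embedding of $\QQ_p(\mu_{p^m})$. By Lagrange interpolation
at a generator of $\OO_{M_m}$, the $\OO_C$-span of the tuples $(s(y))_s$ contains
all tuples with entries in $p^\epsilon\OO_C$. For a given $i$ we can choose $\zeta$
so that $s=\sigma_i$ occurs. Hence the $\OO_C$-span of our vectors contains
$p^{n/2+\epsilon}$ times each basis vector. It follows that $p^{d(n/2+\epsilon)}$ is
an $\OO_C$-linear combination of elements $t_\eta\Res(\log u_1,\dots,\log u_d)$.

{\it The form $\lambda$.} Take $v\in V_{M_n}$ with $x(v)=h-1$, where $h$ generates
$H$. For large $n$ all the characters $\chi\eta$ are ramified. So
$t_\eta\lambda(v)=\eta(h)-1$, which has valuation less than $\epsilon$.

{\it Gauss sums.} Let $\eta_F$ be the restriction of $\eta$ to $F$, with conductor
$\mathfrak f$. For large $n$ there is $c\in F^\times$ such that
$\tau(\chi\eta_F)=\chi(c)\tau(\eta_F)$ for all characters $\chi$ of $D$. Also
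$\tau(\eta_F)$ is $(N\mathfrak f)^{1/2}$ times a root of unity
(\cite[Lemme 4.16]{De}, \cite[\S1]{Ta2}). The ideal $d_FN\mathfrak f$ is the
conductor of $\eta\otimes{\rm Ind}_F^{\QQ_p}1$, which is $p^{dn}$ for large $n$. So
$t_\eta(\varepsilon_{M_n/F})$ is $p^{dn/2}$ times a unit of $\OO_C[D]$.

As $\delta_{V_{M_n}}$ takes integral values, (\ref{zL}) now gives
$$t_\eta(z_{M_n})\in p^{-(d+1)\epsilon}\OO_C[D].$$
By Proposition \ref{measure}, the image of $z$ under $\mathcal G\to D\times\Gamma$
has the form $\sum_{g\in D}z_g\,g$ with $z_g\in\Zu[[\Gamma]][1/p]$, and
$t_\eta(z_{M_n})=\sum_g\eta(z_g)g$. By Weierstrass preparation, $\ord_p\eta(z_g)$
tends to the $\mu$-invariant of $z_g$ as $n\to\infty$. Since $\epsilon$ was
arbitrary, $z_g\in\Zu[[\Gamma]]$. Evaluating at the trivial character of $\Gamma$,
we get $z_L\in\Zu[D]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LT}]
By Proposition \ref{integral}, $z_L$ lies in $\Zb[D]$. It is a unit as soon as
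$\chi(z_L)$ is a unit for each $\chi$ of order prime to $p$. These values are
integral. Their product is a unit, by Lemma \ref{tame} (2) applied to the maximal
subextension of $L/F$ of degree prime to $p$. So each of them is a unit. This
proves Theorem \ref{LT}, and with it Theorems \ref{MT} and \ref{MT2}.
\end{proof}

\begin{Remark}
(1) The first line in the definition of $U_v(\mm)$ is the factor of \cite{Gr} and
\cite{Ku}, and the second is the smoothing factor used at ramified primes in
\cite{DK}. The third is the new one. We use the theorem of \cite{DKS} through
(\ref{etnc}), so this paper does not give an independent proof of (\ref{Kur}). The
proof of Theorem \ref{LT} is purely local.

\noindent(2) Let $p$ be odd, and let $\mm$ be divisible by $p$ and by all the
ramified primes. The elements $\Theta_\mm(\log u_1,\dots,\log u_n)$, for principal
units $u_b$ of $K\otimes\QQ_p$, were studied by Solomon \cite{So}, who conjectured
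their integrality. Jones \cite{Jo} related them to Fitting ideals of ray class
groups, assuming the eTNC at $s=1$. The computation in the proof of Theorem
\ref{MT2} shows that they always lie in $\ZZ_p[G]^-$. Indeed, if the $u_b$ are bases
of local subgroups $\UU_w$ of finite index, the element generates
$\Fitt((Cl_K^\UU)_p^-)$. The general case follows by multilinearity and continuity.

\noindent(3) Theorem \ref{LT} includes $p=2$. Our global theorems, like
(\ref{Kur}), leave out the $2$-component. They also keep the condition on roots of
unity, which makes (\ref{seq}) exact on the left.
\end{Remark}

\end{document}
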